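\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thms}{Theorem}
\theoremstyle{definition}
\newtheorem{exe}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Max}{\operatorname{Max}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Db}{\mathbf{D}^b}

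\begin{document}

\title[A localization theorem for Frobenius twists]{A localization theorem for Frobenius twists in the cohomology of reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the cohomology of a reductive group with coefficients in the $r$-th Frobenius twist of an arbitrary module $M$ in terms of the untwisted module $M^{\otimes p^r}$, on which $(\mathbb Z/p)^r$ acts by permuting the factors. There is no restriction on the type, the rank, the characteristic or $r$. As applications, we describe the cohomology algebras of all Frobenius kernels by the cohomology of a finite group, and we prove cohomological fundamental theorems for the orthogonal and symplectic groups, including in characteristic $2$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\Bbbk$ be an algebraically closed field of characteristic $p>0$, let $G$ be a connected reductive group over $\Bbbk$, and let $M^{(r)}$ be the $r$-th Frobenius twist of a rational $G$-module $M$, where $r\ge1$. The problem of expressing $H^*(G,M^{(r)})$ in terms of untwisted cohomology is the Main Problem of Touz\'e's survey \cite{Tou18}. We give an answer which is valid for all $G$, $p$, $r$ and $M$.

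Put $q=p^r$, and let $E\simeq(\mathbb Z/p)^r$ be the additive group of $\Fq\subset\Bbbk$. Let $M^{\otimes E}$ be the tensor product of $q$ copies of $M$ indexed by $E$. The group $G$ acts on it diagonally, and $E$ acts by translating the indices. Define the Euler class $e\in H^{q-1}(E,\Fp)$ as follows. If $p=2$, it is the product of the nonzero classes $\chi\in H^1(E,\Fp)$. If $p$ is odd, it is the product of their Bocksteins $\beta\chi$, with one $\chi$ taken from each pair $\pm\chi$. Put
\[
L=H^*(E,\Bbbk)[e^{-1}].
\]
Our main result is the following (Theorem \ref{thm:main} and Proposition \ref{pro:product}).

\begin{thms}[Localization theorem]
For every rational $G$-module $M$ there is an isomorphism of graded $L$-modules
\[
H^*(G,M^{(r)})\otimes L\ \xrightarrow{\ \simeq\ }\ H^*(G\times E,M^{\otimes E})[e^{-1}],
\]
which is natural in $M$ and compatible with cup products.
\end{thms}

This has the shape of the localization theorem of Smith theory, with $M^{(r)}$ in the role of the fixed points of $M^{\otimes E}$. If $M$ has a good filtration, the higher cohomology of $G$ disappears from the right hand side, and only the invariants $(M^{\otimes E})^G$ remain. The answer can then be read from the single element
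\[
u=\sum_{a\in\Fq^\times}a^{-1}\,([a]-1)
\]
of the group algebra $\Bbbk E$, which satisfies $u^p=0$ (Theorem \ref{thm:jordan}).

\begin{thms}
Let $M$ be finite dimensional with a good filtration, and let $Y=(M^{\otimes E})^G$. Then
\[
H^*(G,M^{(r)})\simeq\ker(u\colon Y\to Y)\big/u^{p-1}Y.
\]
If $p$ is odd, the dimensions of the even and odd parts of $H^*(G,M^{(r)})$ are the numbers of Jordan blocks of $u$ on $Y$ of size $1$ and of size $p-1$ respectively.
\end{thms}

In this formula the action of $\Fq^\times$ gives the cohomological degree modulo $2(q-1)$, or modulo $q-1$ if $p=2$. The degree itself is given by a filtration (Corollary \ref{cor:degenerate}). We do not obtain a closed formula for the Poincar\'e polynomial in general.

For $M=\Bbbk[G]$, the localization theorem describes the cohomology of the Frobenius kernel $G_r$ (Corollary \ref{cor:kernel}).

\begin{thms}
There is a $G$-equivariant isomorphism of graded algebras
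\[
H^*(G_r,\Bbbk)\otimes L\simeq H^*\big(E,\Bbbk[G^E/G]\big)[e^{-1}].
\]
The variety of homomorphisms $\mathbb G_{a(r)}\to G$ is $G$-equivariantly homeomorphic to the variety of homomorphisms $(\mathbb Z/p)^r\to G$.
\end{thms}

For $r=1$ we obtain an equivariant homeomorphism between $\{x\in\operatorname{Lie}G: x^{[p]}=0\}$ and $\{g\in G:g^p=1\}$. In good characteristic, comparisons of this kind come from Springer maps; see \cite{Sob}. In bad characteristic a Springer map need not exist \cite[Section 4]{BBMR}, but the theorem still holds.

Twisted coefficients govern generic cohomology \cite{CPSK}, and they carry the classes which prove cohomological finite generation \cite{FS,TvdK}. They have been studied mainly by two methods. The first one uses $H^*(G_r,\Bbbk)$. This algebra was computed for $r=1$ and $p$ larger than the Coxeter number by Friedlander and Parshall \cite{FP} and by Andersen and Jantzen \cite{AJ}, and for certain smaller good primes in \cite{BNPP}. Little is known for $r>1$; see \cite[Section 2]{Ben}. The second method uses the strict polynomial functors of Friedlander and Suslin \cite{FS}. It gives untwisting theorems for all $r$, but only for classical groups of large rank \cite{Tou12,Cha,Tou18,Pha}.

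Our starting point is the paper of Pham \cite{Pha}. Following Touz\'e's work on $\GL_n$ \cite{Tou12}, it studies the cohomology of the orthogonal and symplectic groups of rank $n$ with coefficients in the twisted algebra of polynomials in $\ell$ vectors, for $p$ odd and $n\ge q\ell$. In Section \ref{sec:classical} we reduce this problem, for all $p$, $n$, $r$ and $\ell$, to the classical invariants of $q\ell$ vectors. When $2n>q\max(\ell,2)$ we obtain a polynomial algebra on explicit generators. In characteristic $2$ there are generators of a new kind, some of them in odd degree. In odd characteristic our list corrects the one in \cite{Pha} (Remark \ref{rem:correction}).

Here is the idea of the proof. The localized $E$-cohomology of $M^{\otimes E}$ is $M^{(r)}\otimes L$. Hence there is a spectral sequence from the left hand side of the localization theorem to the right hand side, and we must show that every $x\in H^*(G,M^{(r)})$ survives. The tensor power $x^{\otimes E}$ lies in $H^*(G\times E,(M^{\otimes E})^{(r)})$. We remove its twist with an exact functor built from the Steinberg module, and this produces the required class.

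Both ingredients are known. The tensor power of a class is Steenrod's construction, which also underlies the Evens norm and the Tate diagonal \cite{NS}. Its relation with the Frobenius twist is used, for example, by Kaledin \cite{Kal}. The exact functor is Frobenius contraction in the form studied in \cite{And,GK}, and it is closely related to the injectivity of the twisting map \cite{CPS}. Petrov \cite{Pet} used a Frobenius splitting of $BG$ to prove the degeneration of a different spectral sequence. The operator $u$ is analogous to Troesch's $p$-differential on symmetric powers \cite{Tro}. The advantage of tensor powers is that they preserve good filtrations.

\tableofcontents

\section{Review of Frobenius twists and tensor powers}

In this section we fix the notation and recall the two constructions used in the proof. Our reference for algebraic groups is \cite{Jan}.

\subsection{Rational modules}\label{sub:modules}

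All modules are rational. The twist of a vector space $X$ is its base change $X^{(r)}$ along $\lambda\mapsto\lambda^q$, and we write $x^{(r)}=1\otimes x$. Twisting is a semilinear tensor equivalence from the category of $G$-modules to the category of $G$-modules on which $G_r$ acts trivially. We denote its inverse by $X\mapsto X^{(-r)}$. The same applies to $G\times E$, whose $r$-th Frobenius kernel is $G_r$.

A good filtration is an exhaustive ascending filtration whose factors are induced modules $\nabla(\lambda)$. We use the following standard facts.
\begin{enumerate}
\item[(F1)] Tensor products of modules with good filtrations have good filtrations. If $N$ is a Weyl module, for instance $N=\Bbbk$, and $M$ has a good filtration, then $\Ext^{>0}_G(N,M)=0$ \cite[II.4.13, II.4.21]{Jan}. We also have $\Ext^{>0}_G(N,N)=0$.
\item[(F2)] Any finite set of finite dimensional $G$-modules lies in a Serre subcategory which is equivalent to the category of finite dimensional modules over a finite dimensional algebra of finite global dimension, and whose $\Ext$-groups agree with those of $G$ \cite[Chapter II.A]{Jan}.
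\end{enumerate}

\subsection{Localized cohomology}

A subscript $\loc$ means that $e$ is inverted. The class $e$ restricts to zero on every proper subgroup $E'\subset E$, because some nonzero $\chi$ vanishes on $E'$. So $e$ kills all transfers from $E'$. By Shapiro's lemma, $e$ also kills $\Ext^*_{G\times E}(N,Z)$ if $Z$ is a bounded complex induced from $G\times E'$.

\begin{lem}\label{lem:tate}
For every $G$-module $X$, the rule $x^{(r)}\otimes l\mapsto x^{\otimes E}\cdot l$ defines a natural isomorphism of $G$-modules and of $L$-modules
\[
X^{(r)}\otimes L\ \xrightarrow{\ \simeq\ }\ H^*(E,X^{\otimes E})_\loc .
\]
\end{lem}

\begin{proof}
The difference $(x+y)^{\otimes E}-x^{\otimes E}-y^{\otimes E}$ is a sum of transfers from proper subgroups, and $(\lambda x)^{\otimes E}=\lambda^qx^{\otimes E}$. So the map is well defined. It commutes with all linear maps of $X$, hence with the action of $G(\Bbbk)$. A basis $(x_i)$ of $X$ gives a basis of $X^{\otimes E}$ which is permuted by $E$, and whose fixed elements are the $x_i^{\otimes E}$. The other orbits span induced modules, which do not contribute after localization.
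\end{proof}

\subsection{Frobenius contraction}

\begin{lem}
There is a finite dimensional $G$-module $D$ which is injective over $G_r$ and for which $D^{G_r}$ is the trivial $G$-module $\Bbbk$.
\end{lem}

\begin{proof}
Choose a central extension $\widetilde G\to G$ by a torus such that the derived group of $\widetilde G$ is simply connected. Choose a weight $\rho$ of $\widetilde G$ with value $1$ on all simple coroots. The Steinberg module $\St_r=\nabla((q-1)\rho)$ is simple and injective over $\widetilde G_r$ \cite[II.10.2, II.11.8]{Jan}. The central torus acts trivially on $D=\End(\St_r)$, and $\widetilde G_r\to G_r$ is faithfully flat. So $D$ is a $G$-module which is injective over $G_r$, and $D^{G_r}=\Bbbk\cdot\mathrm{id}$ by Schur's lemma.
\end{proof}

For a $G\times E$-module $Y$ we put
\[
\Xi(Y)=\big((D\otimes Y)^{G_r}\big)^{(-r)}.
\]
The functor $\Xi$ is additive, and it is exact because $D\otimes Y$ is injective over $G_r$. It commutes with filtered colimits and with induction from $G\times E'$ to $G\times E$. It sends the scalar $\lambda^q$ to $\lambda$. Since $G_r$ acts trivially on twisted modules, there are natural isomorphisms of $G\times E$-modules
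\begin{equation}\label{eq:projection}
\Xi(Y\otimes Z^{(r)})\simeq\Xi(Y)\otimes Z,\qquad \Xi(Z^{(r)})\simeq Z.
\end{equation}

\section{$\Ext$-groups of the form $\Ext^*_G(N,M^{(r)})$}

For a $G$-module $X$ we put $\Theta X=\Xi(X^{\otimes E})$. Twisting commutes with tensor products, so \eqref{eq:projection} gives
\begin{equation}\label{eq:theta}
\Theta(X\otimes M^{(r)})\simeq\Theta X\otimes M^{\otimes E},\qquad \Theta(M^{(r)})\simeq M^{\otimes E}.
\end{equation}
The goal of this section is the following theorem. Allowing modules $X$ which are not twisted makes an induction possible.

\begin{thm}\label{thm:main}
Let $N$ be a finite dimensional $G$-module with $\Ext^i_G(N,N)=0$ for all $i\ge2$, and let $E$ act trivially on $N$. There is an isomorphism of graded $L$-modules
\[
\Psi_X\colon\Ext^*_G(N,X)\otimes L\ \xrightarrow{\ \simeq\ }\ \Ext^*_{G\times E}(N,\Theta X)_\loc,
\]
natural in the $G$-module $X$. In particular, for every $G$-module $M$,
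\[
\Ext^*_G(N,M^{(r)})\otimes L\simeq\Ext^*_{G\times E}(N,M^{\otimes E})_\loc .
\]
\end{thm}

The hypothesis holds for $N=\Bbbk$, and for Weyl, induced and tilting modules. We fix such an $N$ for the rest of the section.

\subsection{A homological functor}

Let $C$ be a bounded complex of $G$-modules. Then $C^{\otimes E}$ is a bounded complex of $G\times E$-modules, where $E$ acts with the Koszul signs. By the K\"unneth formula, $C\mapsto C^{\otimes E}$ preserves quasi-isomorphisms. The derived category is the localization of the category of complexes at the quasi-isomorphisms. So we obtain functors, which are not additive,
\[
(-)^{\otimes E},\ \Theta\colon\Db(G)\to\Db(G\times E).
\]
An ordering of $E$ identifies $\Bbbk[i]^{\otimes E}$ with $\Bbbk[qi]$. The action of $E$ on this line is trivial, since $E$ is a $p$-group. Hence there are natural isomorphisms
\begin{equation}\label{eq:shift}
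(C[i])^{\otimes E}\simeq C^{\otimes E}[qi],\qquad\Theta(C[i])\simeq(\Theta C)[qi].
\end{equation}
They are compatible with the composition of shifts, up to signs which depend only on the shifts. We define a functor from $\Db(G)$ to graded $L$-modules by
\[
\Scal^*(C)=\Ext^*_{G\times E}(N,\Theta C)_\loc .
\]

\begin{lem}\label{lem:homological}
For every distinguished triangle $C'\to C\to C''\to C'[1]$, the sequence $\Scal^*(C')\to\Scal^*(C)\to\Scal^*(C'')$ is exact. Moreover, the functor $\Scal^*$ is additive and $\Bbbk$-linear.
\end{lem}

\begin{proof}
We may assume that $C'$ is a subcomplex of $C$ with quotient $C''$. Let $F_j\subset C^{\otimes E}$ be the sum of the subcomplexes $C^{\otimes T}\otimes C'^{\otimes(E\setminus T)}$ over the subsets $T\subset E$ of cardinality $j$. This filtration is stable under $G\times E$. We have $F_0=C'^{\otimes E}$ and $F_q/F_{q-1}=C''^{\otimes E}$, and in general
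\[
F_j/F_{j-1}=\bigoplus_{|T|=j}C''^{\otimes T}\otimes C'^{\otimes(E\setminus T)} .
\]
For $0<j<q$, no such subset $T$ is stable under $E$. So $F_j/F_{j-1}$ is a sum of complexes induced from subgroups $G\times E'$ with $E'\ne E$, and the same is true after applying $\Xi$. It follows that
\[
\Scal^*(C')\to\Ext^*_{G\times E}(N,\Xi F_{q-1})_\loc
\]
is an isomorphism. The exact sequence $0\to\Xi F_{q-1}\to\Theta C\to\Theta C''\to0$ now gives the first assertion.

Applying it to split triangles, and noting that $\Scal^*(0)=0$, we see that $\Scal^*$ preserves finite direct sums. Hence it is additive. Finally, a scalar $\lambda$ acts on $C^{\otimes E}$ by $\lambda^q$, and therefore on $\Theta C$ by $\lambda$.
\end{proof}

\subsection{The spectral sequence}

\begin{lem}\label{lem:ss}
Let $X$ be a finite dimensional $G$-module. There is a natural spectral sequence of $L$-modules which converges to $\Scal^*(X)$, has finitely many nonzero columns, and has $\Ext^a_G(N,X)\otimes L$ as the $a$-th column of its second page.
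\end{lem}

\begin{proof}
The Hochschild--Serre spectral sequence for the normal subgroup $E$ of $G\times E$,
\[
\Ext^a_G\big(N,H^b(E,\Theta X)\big)\Longrightarrow\Ext^{a+b}_{G\times E}(N,\Theta X),
\]
is a spectral sequence of $H^*(E,\Bbbk)$-modules. Every $H^b(E,\Theta X)$ is a subquotient of a finite sum of copies of $\Theta X$. By (F2), only finitely many columns are nonzero. So we may invert $e$ without affecting convergence.

The cochains of $E$, their differential, and their products with $\Fp$-valued cocycles are defined by additive operations. The exact functor $\Xi$ therefore commutes with $H^*(E,-)$, compatibly with the action of $H^*(E,\Fp)$. By Lemma \ref{lem:tate} and \eqref{eq:projection} we obtain natural $L$-linear isomorphisms
\[
H^*(E,\Theta X)_\loc\simeq\Xi\big(X^{(r)}\otimes_{\Fp}H^*(E,\Fp)_\loc\big)\simeq X\otimes L .\qedhere
\]
\end{proof}

Denote the edge map of this spectral sequence by
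\[
\varepsilon_X\colon\Scal^*(X)\to\Hom_G(N,X)\otimes L.
\]
For $X=N$ the columns $a\ge2$ vanish, so $\varepsilon_N$ is surjective. We choose
\[
\eta\in\Scal^0(N)\quad\text{with}\quad\varepsilon_N(\eta)=\mathrm{id}_N\otimes1 .
\]
This element is unique if also $\Ext^1_G(N,N)=0$. For $N=\Bbbk$ we have $\Theta\Bbbk=\Bbbk$ and $\eta=1$.

\subsection{Proof of Theorem \ref{thm:main}}

Let $C\in\Db(G)$. We regard $x\in\Ext^i_G(N,C)$ as a morphism $N\to C[i]$ and put
\[
\theta_C(x)=\Scal^0(x)(\eta)\in\Scal^0(C[i])\simeq\Scal^{qi}(C).
\]
This is $\Bbbk$-linear in $x$ by Lemma \ref{lem:homological}. It extends to an $L$-linear map
\[
\theta_C\colon\Ext^*_G(N,C)\otimes L\to\Scal^*(C),
\]
which is natural in $C$. We show in three steps that $\theta_X$ is bijective for every module $X$.

\emph{Step 1.} Suppose that $X$ is finite dimensional and that $\Ext^{>0}_G(N,X)=0$. Then $\varepsilon_X$ is bijective by Lemma \ref{lem:ss}. For $f\in\Hom_G(N,X)$, naturality of the edge map gives
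\[
\varepsilon_X\theta_X(f)=f_*\varepsilon_N(\eta)=f\otimes1.
\]
So $\theta_X$ is the inverse of $\varepsilon_X$.

\emph{Step 2.} Under \eqref{eq:shift}, the maps $\theta_C$ and $\theta_{C[1]}$ agree up to sign on each summand $\Ext^i\otimes L^j$. So one of them is bijective if and only if the other one is. The source and the target of $\theta$ are both homological functors. By the five lemma, if $\theta$ is bijective for two terms of a distinguished triangle, then it is bijective for the third. By (F2), every finite dimensional module has a finite coresolution by modules as in Step 1. Hence $\theta_X$ is bijective for all finite dimensional $X$.

\emph{Step 3.} Every module is the union of its finite dimensional submodules. Since $N$ is finite dimensional, the source and the target of $\theta_X$ commute with such unions. So $\theta_X$ is always bijective.

For $x\in\Ext^i_G(N,X)$ and $l\in L$ we now put
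\begin{equation}\label{eq:psi}
\Psi_X(x\otimes l)=(-1)^{\binom q2\binom i2}\,\theta_X(x)\,e^{-i}\,l .
\end{equation}
This differs from $\theta_X$ by an automorphism of the source. It preserves degrees because $qi-(q-1)i=i$. The last assertion of the theorem follows from \eqref{eq:theta}.\qed

\begin{cor}\label{cor:degenerate}
The spectral sequence of Lemma \ref{lem:ss} degenerates at its second page. In particular, if $M$ is finite dimensional, then $H^a(G,M^{(r)})\otimes L$ is the $a$-th graded piece of the Hochschild--Serre filtration of $H^*(G\times E,M^{\otimes E})_\loc$.
\end{cor}

\begin{proof}
The ring $L$ is free of finite rank over a central subring $L_0$ which is a domain. We take $L_0=L$ if $p=2$, and the subalgebra generated by $e^{-1}$ and the $\beta\chi$ otherwise. The second page is free over $L_0$, and by the theorem it has the same finite rank as the abutment. A first nonzero differential would lower this rank.
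\end{proof}

\subsection{Compatibility with the products}

We now take $N=\Bbbk$ and write $\Psi(x)$ for $\Psi_X(x\otimes1)$.

\begin{pro}\label{pro:product}
Let $x\in H^i(G,X)$ and $y\in H^j(G,M^{(r)})$. Under \eqref{eq:theta} we have
\[
\Psi(x\smile y)=\Psi(x)\smile\Psi(y).
\]
\end{pro}

\begin{proof}
Let $P(x)\colon\Bbbk\to X^{\otimes E}[qi]$ be the tensor power of $x$, so that $\theta(x)=\Xi P(x)$. The isomorphism $(\Bbbk[i]\otimes\Bbbk[j])^{\otimes E}\simeq\Bbbk[i]^{\otimes E}\otimes\Bbbk[j]^{\otimes E}$ exchanges a factor of degree $i$ with a factor of degree $j$ exactly $\binom q2$ times. Hence
\[
P(x\smile y)=(-1)^{\binom q2ij}P(x)\smile P(y).
\]
Put $Z=M^{\otimes E}[qj]$. The product $P(x)\smile P(y)$ is the composite
\[
\Bbbk\xrightarrow{\ P(y)\ }Z^{(r)}\xrightarrow{\ P(x)\otimes\mathrm{id}\ }X^{\otimes E}[qi]\otimes Z^{(r)}.
\]
The first isomorphism in \eqref{eq:projection} is an isomorphism of exact functors of $Y$, so it passes to the derived category. Thus $\Xi$ sends the second arrow to $\Xi P(x)\otimes\mathrm{id}_Z$, and it sends the composite to $\theta(x)\smile\theta(y)$. The signs in \eqref{eq:psi} cancel the remaining sign, since $\binom{i+j}2=\binom i2+\binom j2+ij$.
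\end{proof}

This completes the proof of the localization theorem.

\section{Study of the tensor invariants}

In this section we turn Theorem \ref{thm:main} into a statement of linear algebra, using Carlson's shifted cyclic subgroups \cite{Car}. The group $\Fq^\times$ acts on $E$ by multiplication, hence on $M^{\otimes E}$ by permuting the factors.

\begin{thm}\label{thm:jordan}
Let $N$ be a Weyl module, let $M$ be a finite dimensional module with a good filtration, and put $Y=\Hom_G(N,M^{\otimes E})$.
\begin{enumerate}
\item There is a natural isomorphism
\[
\Ext^*_G(N,M^{(r)})\simeq\ker(u\colon Y\to Y)/u^{p-1}Y.
\]
\item All Jordan blocks of $u$ on $Y$ have size $1$, $p-1$ or $p$. If $p$ is odd, the numbers of blocks of size $1$ and $p-1$ are the dimensions of the even and odd parts of $\Ext^*_G(N,M^{(r)})$ respectively.
\item An element $c\in\Fq^\times$ acts on the image of $\Ext^{2j}_G(N,M^{(r)})$ by $c^{pj}$, and on the image of $\Ext^{2j+1}_G(N,M^{(r)})$ by $c^{pj+p-1}$.
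\end{enumerate}
\end{thm}

\subsection{The operator $u$}

Let $R\subset\Bbbk E$ be the subalgebra generated by $u$. The automorphism of $\Bbbk E$ induced by $c\in\Fq^\times$ multiplies $u$ by the scalar $c$.

\begin{lem}\label{lem:u}
We can write $\Bbbk E=\Bbbk[u_1,\dots,u_r]/(u_1^p,\dots,u_r^p)$ with $u_1=u$. The restriction of $e$ to $R$ is not nilpotent.
\end{lem}

\begin{proof}
Let $\mathfrak m$ be the augmentation ideal of $\Bbbk E$, and let $\bar u$ be the class of $u$ in $\mathfrak m/\mathfrak m^2=\Bbbk\otimes_{\Fp}E$. The linear form $\lambda\otimes a\mapsto\lambda a$ sends $\bar u$ to $q-1\neq0$. So $\bar u\ne0$, which gives the first assertion.

The homomorphisms $\chi\colon E\to\Fp$ with $\chi(\bar u)=0$ form a proper subgroup of $\Hom(E,\Fp)$. It is stable under $\Fq^\times$, so it is zero. Hence, for every $\chi\ne0$, the induced map $R\to\Bbbk[\mathbb Z/p]$ is an isomorphism. Each factor of $e$ therefore restricts to a periodicity class of $R$.
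\end{proof}

\subsection{Proof of Theorem \ref{thm:jordan}}

By (F1) we have $\Ext^*_{G\times E}(N,M^{\otimes E})=H^*(E,Y)$. Let $x_1,\dots,x_m$ be a homogeneous basis of $\Ext^*_G(N,M^{(r)})$. For $s$ large, each $\Psi(x_j)e^s$ is the image of a class in $H^{d_j}(E,Y)$, where $d_j=\deg x_j+s(q-1)$. These classes define a morphism
\[
f\colon\bigoplus_j\Bbbk[-d_j]\to Y
\]
in $\Db(\Bbbk E)$. By Theorem \ref{thm:main}, its cone $Z$ satisfies $\Ext^*_{\Bbbk E}(\Bbbk,Z)_\loc=0$.

The action of $e$ on $\Ext^*_{\Bbbk E}(\Bbbk,Z)$ is a Yoneda product, so it does not depend on the coproduct of $\Bbbk E$. We use the coproduct for which the $u_i$ are primitive, so that $R$ is a Hopf subalgebra. The complex $Z$ is built from shifts of $\Bbbk$ by finitely many cones. Hence $\Ext^*_{\Bbbk E}(Z,Z)_\loc=0$, and a power of $e$ kills $\mathrm{id}_Z$. Then a power of $\res(e)$ kills the identity of $Z|_R$. By Lemma \ref{lem:u}, $Z|_R$ is zero in the stable category of $R$.

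Thus $f$ gives a stable isomorphism $\bigoplus_j\Omega^{d_j}\Bbbk\simeq Y|_R$. The $R$-module $\Omega^d\Bbbk$ is a Jordan block of size $1$ for $d$ even and of size $p-1$ for $d$ odd. If $p$ is odd, then $d_j\equiv\deg x_j$ modulo $2$. This proves (2).

In Tate cohomology, we conclude that $x\otimes l\mapsto\res\Psi(x)\cdot l$ is an isomorphism
\[
\bigoplus_i\Ext^i_G(N,M^{(r)})\otimes\widehat H^{-i}(R,\Bbbk)\ \xrightarrow{\ \simeq\ }\ \widehat H^0(R,Y)=\ker(u)/u^{p-1}Y .
\]
Each $\widehat H^{-i}(R,\Bbbk)$ is a line, so this proves (1).

The minimal resolution of $\Bbbk$ over $R$ shows that $c\in\Fq^\times$ acts on $H^1(R,\Bbbk)$ by $c^{-1}$ and on $H^2(R,\Bbbk)$ by $c^{-p}$. So it acts on $\widehat H^{-2j}(R,\Bbbk)$ by $c^{pj}$ and on $\widehat H^{-2j-1}(R,\Bbbk)$ by $c^{pj+p-1}$. To prove (3), it remains to see that $\res\Psi(x)$ is invariant.

The group $\Fq^\times$ acts on the functor $\Scal^*$, and $\eta$ is invariant because it is unique. The isomorphisms \eqref{eq:shift} are equivariant up to $\sgn^i$, where $\sgn(c)\in\Bbbk$ is the sign of $c$ as a permutation of $E$. So $c$ multiplies $\theta(x)$ by $\sgn(c)^i$ if $x$ has degree $i$. We have $\sgn(c)=c^{(q-1)/2}$ for $p$ odd and $\sgn(c)=1$ for $p=2$. In both cases $c$ acts by $\sgn(c)$ on the line $H^{q-1}(R,\Bbbk)$, which is spanned by $\res(e)$. Hence $\res(\theta(x)e^{-i})$ is invariant.\qed

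\begin{exe}
(1) Let $G=\GL_n$ with $n\ge q$, let $M=\Bbbk^n$, and let $N$ be the Weyl module of a partition $\lambda$ of $q$. Then $Y$ is the Specht module of $\lambda$. So the extensions from the Weyl functor of $\lambda$ to the twist functor $I^{(r)}$ are counted by the non-projective Jordan blocks of $u$ on this Specht module.

(2) Let $p=2$, let $G$ be arbitrary, and let $M=\nabla(\lambda)$. Write $M_{\mathbb C}$ for the corresponding complex representation. By (F1), $Y=(M^{\otimes E})^G$ is the reduction of a lattice in the invariants of $M_{\mathbb C}^{\otimes E}$. Hence $H^*(G,M^{(1)})$ has total dimension $1$ if $M_{\mathbb C}$ is self-dual, and it vanishes otherwise.

Suppose that $M_{\mathbb C}$ is self-dual and that $M_{\mathbb C}^{\otimes2}$ is a sum of $m$ distinct simple modules. The invariants of $M_{\mathbb C}^{\otimes4}$ form the commutative algebra $\End_{G_{\mathbb C}}(M_{\mathbb C}^{\otimes2})$, on which $(12)(34)$ acts by an inner automorphism. So all double transpositions act trivially, and $\dim H^*(G,M^{(2)})=m$. For the adjoint module of the exceptional group of type $E_8$, this dimension is $5$.
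\end{exe}

\section{Cohomology algebras $H^*(G,A^{(r)})$ and Frobenius kernels}

In this section we apply the localization theorem to algebras. For a finitely generated graded commutative algebra $H$, we write $\Max H$ for the affine variety of algebra maps $H\to\Bbbk$.

\begin{thm}\label{thm:algebra}
Let $A$ be a finitely generated commutative $G$-algebra with a good filtration, and put $B=(A^{\otimes E})^G$.
\begin{enumerate}
\item There is an isomorphism of graded $L$-algebras
\[
H^*(G,A^{(r)})\otimes L\simeq H^*(E,B)_\loc.
\]
\item Each point of $\Max L$ determines a finite bijective morphism
\[
(\Max B)^E\to\Max H^*(G,A^{(r)}).
\]
\end{enumerate}
Both are natural in $A$.
\end{thm}

\subsection{Proof of Theorem \ref{thm:algebra}}

Assertion (1) follows from the localization theorem and (F1). The algebra $B$ is finitely generated because $G$ is reductive. We recall Evens' theorem \cite{Eve}: if $K$ is a commutative noetherian ring with trivial $E$-action and $Y$ is a finitely generated $KE$-module, then $H^*(E,Y)$ is finitely generated over $H^*(E,K)$. With $K=B^E$, it shows that $H^*(E,B)_\loc$ is a finitely generated algebra. So is its quotient $H^*(G,A^{(r)})$, obtained from any algebra map $L\to\Bbbk$.

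For (2) we adapt Quillen's method \cite{Qui} to the coefficients $B$. Let $I\subset B$ be the radical ideal of $(\Max B)^E$, and consider
\[
\pi\colon H^*(E,B)_\loc\to H^*(E,B/I)_\loc=(B/I)\otimes L .
\]
For $f\in B$, the invariant $\prod_{a\in E}a\cdot f$ is sent to $f^q\otimes1$. We claim that every element of $\ker\pi$ is nilpotent.

Let $J\subset B^E$ be the ideal spanned by the transfers from proper subgroups. Let $z\in\Max B$ have stabilizer $E'\neq E$. Choose a function which is $1$ at $z$ and $0$ on the rest of its orbit. The transfer of its $E'$-norm lies in $J$ and has value $1$ at $z$. By the Nullstellensatz, a power of $I$ is contained in $JB$.

Now apply Evens' theorem to the module $\bigoplus_jJ^jB$ over the Rees algebra $\bigoplus_jJ^j$. For $j$ large it gives
\[
H^*(E,J^jB)=J\cdot H^*(E,J^{j-1}B).
\]
The image of this group in $H^*(E,B)$ is killed by $e$, because $e$ kills $J$. An element $y\in\ker\pi$ comes from $H^*(E,I)_\loc$, so $y^m$ comes from $H^*(E,I^m)_\loc$. For $m$ large we have $I^m\subset J^jB$, and then $y^m=0$. This proves the claim.

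It follows that $\pi$ induces a finite bijective morphism
\[
(\Max B)^E\times\Max L\to\Max H^*(G,A^{(r)})\times\Max L
\]
over $\Max L$. Taking a fibre gives (2).\qed

\subsection{Frobenius kernels}

\begin{cor}\label{cor:kernel}
There is a $G$-equivariant isomorphism of graded algebras
\[
H^*(G_r,\Bbbk)\otimes L\simeq H^*(E,\Bbbk[G^E/G])_\loc .
\]
The varieties $\Hom(E,G)$, $\Max H^*(G_r,\Bbbk)$ and $\Hom(\mathbb G_{a(r)},G)$ are $G$-equivariantly homeomorphic.
\end{cor}

\begin{proof}
Take $A=\Bbbk[G]$, with $G$ acting by right translations. It has a good filtration \cite[II.4.20]{Jan}. The $q$-th power map identifies $A^{(r)}$ with $\Bbbk[G/G_r]$. Since $G/G_r$ is affine, Shapiro's lemma gives $H^*(G,A^{(r)})=H^*(G_r,\Bbbk)$. So the isomorphism is given by Theorem \ref{thm:algebra}(1). It is equivariant by naturality with respect to left translations.

A point of $G^E/G$ has a unique representative $\gamma\colon E\to G$ with $\gamma(0)=1$. It is fixed by $E$ if and only if $\gamma(a'+a)=\gamma(a')\gamma(a)$ for all $a,a'\in E$. So the fixed variety is $\Hom(E,G)$, and left translations act on it by conjugation. Theorem \ref{thm:algebra}(2) gives the first homeomorphism. The natural homeomorphism $\Hom(\mathbb G_{a(r)},G)\to\Max H^*(G_r,\Bbbk)$ is due to Suslin, Friedlander and Bendel \cite[Theorem 5.2]{SFB}.
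\end{proof}

\begin{rem}
The localization theorem also gives a new proof of the finite generation theorem of Friedlander and Suslin \cite{FS} for infinitesimal group schemes, which needs no universal classes. Let $G=\GL_n$. We have just seen that $H^*(G_r,\Bbbk)$ is finitely generated. For a finite dimensional $G$-module $X$, Theorem \ref{thm:main} applied to $X\otimes\Bbbk[G]^{(r)}$ gives
\[
H^*(G_r,X)\otimes L\simeq H^*\big(E,(\Theta X\otimes\Bbbk[G^E])^G\big)_\loc .
\]
By Proposition \ref{pro:product} and Evens' theorem, $H^*(G_r,X)$ is a finite $H^*(G_r,\Bbbk)$-module. Every simple $G_r$-module extends to $G$, so this holds for every finite dimensional $G_r$-module. Every infinitesimal group scheme embeds in some $G_r$, and Shapiro's lemma finishes the proof.
\end{rem}

\section{Cohomology of the orthogonal and symplectic groups}\label{sec:classical}

In this section $V=\Bbbk^{2n}$, and $G$ is either $\Sp_{2n}$ or $\SO_{2n}$. We denote the invariant bilinear form by $b$. In the orthogonal case $b$ is the polarization of the quadratic form $Q$, and $\SO_{2n}$ is the identity component of the orthogonal group. Let $A=S^*(V^{\vee\oplus\ell})$ be the algebra of polynomials in $\ell$ vectors.

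The algebra $A$ has a good filtration. Indeed, each $S^d(V^\vee)$ is an induced module in the symplectic case. In the orthogonal case, its filtration by powers of $Q$ is a good filtration when $n\ge2$ \cite[II.2.17, II.2.18]{Jan}, and $\SO_2$ is a torus. So Theorem \ref{thm:algebra} gives, for all $p$, $n$, $r$ and $\ell$,
\begin{equation}\label{eq:allranks}
H^*(G,A^{(r)})\otimes L\simeq H^*\big(E,\Bbbk[V^{\oplus q\ell}]^G\big)_\loc .
\end{equation}
For $G=\Sp_{2n}$, the ring of invariants is the coordinate ring of the variety of alternating forms of rank at most $2n$ on $(\Bbbk E)^{\ell}$ \cite{dCP}. Hence $\Max H^*(G,A^{(r)})$ is homeomorphic to the variety of $E$-invariant forms of this kind. Our purpose is to make \eqref{eq:allranks} explicit in large rank.

Let $\Ecal_r$ be the algebra of self-extensions of the strict polynomial functor $I^{(r)}$. By \cite[Theorem 4.10 and Corollary 3.13]{FS},
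\begin{equation}\label{eq:FS}
\Ecal_r=\Bbbk[z_1,\dots,z_r]/(z_1^p,\dots,z_r^p),\qquad\deg z_i=2p^{i-1},
\end{equation}
and evaluation identifies $\Ecal_r$ with $\Ext^*_{\GL_n}(\Bbbk^{n(r)},\Bbbk^{n(r)})$ if $n\ge q$. For $0\le h<q$, let $\zeta_h$ be the unique monomial of degree $2h$. Letting it act on the first factor of the invariant $b^{(r)}$, we get a class
\[
\zeta_hb\in H^{2h}(G,V^{\vee(r)}\otimes V^{\vee(r)}).
\]
We denote by $(h|i|j)\in H^{2h}(G,A^{(r)})$ its image under the multiplication of the $i$-th and $j$-th copies of $V^{\vee(r)}$.

\begin{thm}[Cohomological fundamental theorems]\label{thm:fft}
Suppose that $2n>q\max(\ell,2)$. Then $H^*(G,A^{(r)})$ is a polynomial algebra. Its generators are the classes $(h|i|j)$ with $0\le h<q$ and $1\le i<j\le\ell$, together with the following classes for each $1\le i\le\ell$.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|}
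\hline
 & $\Sp_{2n}$ & $\SO_{2n}$\\
\hline
$p$ odd & $(h|i|i)$, $0\le h<q$, $h$ odd & $(h|i|i)$, $0\le h<q$, $h$ even\\
\hline
$p=2$ & $(h|i)$, $1\le h\le q-1$ & $Q_i$ and $(h|i)$, $2\le h\le q$\\
\hline
\end{tabular}
\end{center}
Here $Q_i$ is the twisted quadratic form in the $i$-th vector, and $(h|i)$ spans $H^h(G,V^{\vee(r)})$ for the $i$-th copy of $V^{\vee(r)}$.
\end{thm}

If $p$ is odd, these generators are defined for the full orthogonal group, which therefore has the same cohomology as $\SO_{2n}$. We assume from now on that $2n>q\max(\ell,2)$.

\subsection{Counting the generators}

We grade $A$ and $H^*(G,A^{(r)})$ by the multidegree in the $\ell$ vectors, and we write $\mathbf e_1,\dots,\mathbf e_\ell$ for the basis of $\mathbb N^\ell$.

\begin{lem}\label{lem:count}
The algebra $H^*(G,A^{(r)})$ is polynomial, on the following generators:
\begin{enumerate}
\item $q$ generators of multidegree $\mathbf e_i+\mathbf e_j$, for each $i<j$;
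\item $(q-1)/2$ generators of multidegree $2\mathbf e_i$ if $p$ is odd, and $q-1$ generators of multidegree $\mathbf e_i$ if $p=2$, for each $i$;
\item in the orthogonal case, one further generator of multidegree $2\mathbf e_i$, for each $i$.
\end{enumerate}
\end{lem}

\begin{proof}
The algebra $B=(A^{\otimes E})^G$ consists of the invariants of $q\ell<2n$ vectors $v_{i,a}$, where $1\le i\le\ell$ and $a\in E$. It is the polynomial algebra on the values of $b$ on unordered pairs of distinct vectors, together with the $Q(v_{i,a})$ in the orthogonal case \cite{dCP,DF}. Indeed, these functions are algebraically independent, because a generic alternating or quadratic form on $\Bbbk^{2n}$ is isometric to the given one. They generate $B$ because, by the good filtration, its Hilbert series is the same as in characteristic zero.

The group $E$ permutes these variables. For $p=2$ there are no signs. For $p$ odd, $E$ acts freely on the unordered pairs, so we can order the pairs invariantly. The monomials then form a basis of $B$ which is permuted by $E$. The fixed monomials span the polynomial algebra $B_0$ generated by the products of the variables over each orbit. Hence $B_0\otimes L\to H^*(E,B)_\loc$ is an isomorphism of algebras.

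For $i<j$, the variables $b(v_{i,a},v_{j,a'})$ form $q$ orbits, indexed by $a-a'$. Each orbit product has degree one in every $v_{i,a}$ and in every $v_{j,a}$. For $i=j$ the orbits are indexed by $\pm(a-a')\ne0$. The orbit product has degree two in every $v_{i,a}$ if $p$ is odd, and degree one if $p=2$. Finally, the $Q(v_{i,a})$ form one orbit for each $i$.

By naturality, \eqref{eq:allranks} sends multidegree $\mu$ to the part of degree $\mu_i$ in every $v_{i,a}$. Base change along an algebra map $L\to\Bbbk$ now gives an isomorphism of $\mathbb N^\ell$-graded algebras $H^*(G,A^{(r)})\simeq B_0$.
\end{proof}

It follows that any homogeneous lift of a basis of the indecomposables is a system of polynomial generators. Put $W_r=H^*(G,V^{\vee(r)})$.

\begin{lem}\label{lem:two}
The cup product and the classes $\zeta_hb$ give a graded isomorphism
\[
(W_r\otimes W_r)\oplus\Ecal_r\simeq H^*(G,V^{\vee(r)}\otimes V^{\vee(r)}).
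\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:count} for $\ell=2$, the cup product is injective and its cokernel has dimension $q$. Restrict to the Levi subgroup $\GL_n$, for which $V=\Bbbk^n\oplus\Bbbk^{n\vee}$. This kills $W_r$, because the centre of $\GL_n$ has no zero weight on $V^{\vee(r)}$. Since $n\ge q$, the classes $\zeta_hb$ remain linearly independent, as we see from their components in $\Ext^*_{\GL_n}(\Bbbk^{n(r)},\Bbbk^{n(r)})$. So they form a basis of the cokernel.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fft}}

By Lemma \ref{lem:two}, the classes $(h|i|j)$ with $i<j$ are the generators in Lemma \ref{lem:count}(1). It remains to identify the generators which involve a single vector.

\emph{The case $p$ odd.} Here $W_r=0$, so Lemma \ref{lem:two} identifies the algebra $\Ext^*_G(V^{(r)},V^{(r)})$ with $\Ecal_r$. Taking adjoints with respect to $b$ gives a graded anti-involution $\tau$ of this algebra. The exchange of the two factors of $V^{\vee(r)}\otimes V^{\vee(r)}$ acts on cohomology as $\sigma\tau$, where $\sigma=1$ for $\SO_{2n}$ and $\sigma=-1$ for $\Sp_{2n}$. So $H^*(G,S^2V^{\vee(r)})$ is the $\sigma$-eigenspace of $\tau$. By Lemma \ref{lem:count}, it has dimension $(q+\sigma)/2$. The dimensions of the two eigenspaces of $\tau$ therefore differ by one.

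By \eqref{eq:FS} we have $\tau(z_i)=\pm z_i$. If $m$ of these signs are positive, the dimensions of the eigenspaces differ by $p^m$. So $m=0$, and $\tau(\zeta_h)=(-1)^h\zeta_h$. Thus the classes $(h|i|i)$ with $(-1)^h=\sigma$ form a basis of $H^*(G,S^2V^{\vee(r)})$, as required.

\emph{The case $p=2$.} Put $\delta=0$ for $\Sp_{2n}$ and $\delta=1$ for $\SO_{2n}$. The two lemmas hold with $r$ replaced by any $s$ with $0\le s\le r$; for $s=0$ they are classical invariant theory. We show by induction on $s$ that $W_s$ has Poincar\'e polynomial
\begin{equation}\label{eq:poincare}
w_s(t)=t^\delta\sum_{h=1}^{2^s-1}t^h .
\end{equation}
This holds for $s=0$, since $W_0=0$. Assume it for some $s<r$, and put $U=V^{\vee(s)}$. As $W_s$ lives in positive degrees, the lemmas give
\[
H^*(G,U\otimes U)=W_s^{\otimes2}\oplus\Ecal_s,\qquad H^*(G,S^2U)=S^2(W_s)\oplus(\Bbbk Q)^{\oplus\delta}.
\]
Let $\lambda(t)$ and $\epsilon(t)=\sum_{h<2^s}t^{2h}$ be the Poincar\'e polynomials of $\Lambda^2(W_s)$ and of $\Ecal_s$. We use the exact sequences
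\[
0\to\Lambda^2U\to U\otimes U\to S^2U\to0,\qquad 0\to U^{(1)}\to S^2U\to\Lambda^2U\to0 .
\]

The map $H^*(G,U\otimes U)\to H^*(G,S^2U)$ is surjective in positive degrees. It is zero in degree zero, because $b$ is alternating. So $H^*(G,\Lambda^2U)$ has Poincar\'e polynomial $\lambda+\epsilon+\delta t$, and it injects into $H^*(G,U\otimes U)$ in all degrees other than $1$.

Since $H^1(G,S^2U)=0$, the map $\kappa\colon H^*(G,S^2U)\to H^*(G,\Lambda^2U)$ has the same kernel as the map induced by the polarization $S^2U\to U\otimes U$. The latter sends $xy$ to $x\otimes y+y\otimes x$ for $x,y\in W_s$, and it sends $Q$ to $b$. Hence $\ker\kappa$ is spanned by the squares of the elements of $W_s$, and the image of $\kappa$ has Poincar\'e polynomial $\lambda+\delta$. The second exact sequence now gives
\[
w_{s+1}(t)=w_s(t^2)+t\,\big(\epsilon(t)+\delta t-\delta\big),
\]
which is \eqref{eq:poincare} for $s+1$.

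For $s=r$ we obtain the classes $(h|i)$. They have positive degree, so $Q_i$ is indecomposable, and it is the generator in Lemma \ref{lem:count}(3).\qed

\begin{rem}\label{rem:correction}
The main theorem of \cite{Pha} lists all the classes $(h|i|i)$ as generators in the orthogonal case, and none of them in the symplectic case. The sign $(-1)^h$ found above changes this part of the list. Here is a check which does not use our results. By characters, the Euler characteristic of $H^*(G,M^{(1)})$ for $M=\nabla(\lambda)$ is the trace of a $p$-cycle on the invariants of $M_{\mathbb C}^{\otimes p}$. Take $p=3$, $G=\Sp_{2n}$ and $M=S^2V^\vee$. Then $M_{\mathbb C}$ is the adjoint representation, and these invariants are spanned by the Cartan $3$-form. So the Euler characteristic is $1$, and $H^*(\Sp_{2n},S^2V^{\vee(1)})$ is nonzero for every $n$. In the range of Theorem \ref{thm:fft} it is spanned by $(1|1|1)$.
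\end{rem}

\end{document}
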